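# Prefix Discrepancy with Doubly Logarithmic Dependence on the Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** The prefix discrepancy problem asks for signs for $T$ vectors in the Euclidean unit ball of $\mathbb R^d$ that keep every prefix sum small in $\ell_\infty$. Banaszczyk proved the bound $O(\sqrt{\log d+\log T})$. Bansal, Jiang, Meka, Singla and Sinha improved this to $O(\sqrt{\log d+\log\log T})$ for slightly perturbed vectors, and showed that their bound is optimal if Banaszczyk's is tight. We improve the dependence on $T$ exponentially in both results.

- For perturbed vectors we prove $O\big(\sqrt{\log d}\,\log^5(2+\log\log T/\log d)\big)$. This is never worse than the earlier bound, and is at most $O\big(\sqrt{\log d}\,(\log\log\log T)^5\big)$.
- For arbitrary vectors we prove $O\big(\sqrt{\log d}\,\log^5(2+\log T/\log d)\big)$. Thus a doubly logarithmic dependence on $T$ needs no smoothing, and Banaszczyk's bound is not tight for any length superpolynomial in $d$.

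## 1 Introduction

Let $v_1,\dots,v_T$ lie in the Euclidean unit ball $\mathbb B_2^d$, where $d\ge2$ and $T\ge3$. Their *prefix discrepancy* is
$$\mathsf{PrefixDisc}(v_1,\dots,v_T)=\min_{x\in\{\pm1\}^T}\ \max_{s\le T}\Big\|\sum_{t\le s}x_tv_t\Big\|_\infty .$$
The problem goes back to Spencer [Spe77]. Bárány and Grinberg [BG81] bounded this quantity by $2d$. Among bounds that are logarithmic in $d$, the benchmark is Banaszczyk's.

**Theorem 1.1** ([Ban12]). *For all $v_1,\dots,v_T\in\mathbb B_2^d$, we have $\mathsf{PrefixDisc}=O(\sqrt{\log d+\log T})$.*

Several neighbouring questions were settled in 2026. Guo, Fang and Lu [GFL26] proved the Komlós conjecture, which concerns only the final sum, and Karingula and Lovett [KL26] gave an elementary proof. Kintali [Kin26] showed that no constant bound holds for prefixes: there are sequences of length $\exp(O(d^2))$ with prefix discrepancy $\Omega(\sqrt{\log d})$. In the Euclidean norm, OpenAI [OAI26] obtained the optimal bound $O(\sqrt d)$ for every $T$, following work of Dutta, Jha and Jiang [DJJ26]. None of these upper bounds improves Theorem 1.1 when $\log T\le d$.

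### 1.1 Smoothed Analysis of Prefix Discrepancy

In the smoothed model of Bansal, Jiang, Meka, Singla and Sinha [BJMSS22], the input is $v_t=\bar v_t+\hat v_t$. The vectors $\bar v_t\in\mathbb B_2^d$ are arbitrary, and the $\hat v_t\in\mathbb B_2^d$ are independent with $\mathsf{Cov}(\hat v_t)\succeq\epsilon^2I$. Their main theorem gives prefix discrepancy $O(\sqrt{\log d+\log\log T})$ with high probability, provided $\epsilon\ge1/\mathrm{poly}(d,\log T)$. We prove the following.

**Theorem 1.2** (Smoothed bound). *Fix $c>0$. For every $\epsilon\in(0,1]$, with probability at least $1-T^{-c}$,*
$$\mathsf{PrefixDisc}(v_1,\dots,v_T)=O\Big(\sqrt{\log d}\,\log^5\Big(2+\frac{\log(1/\epsilon)+\log\log T}{\log d}\Big)\Big).$$

To compare the two results, take $\epsilon\ge1/\mathrm{poly}(d,\log T)$ and $u=\log\log T/\log d$. The earlier bound is $\sqrt{\log d}\cdot\sqrt{1+u}$, and Theorem 1.2 replaces $\sqrt{1+u}$ by $\log^5(2+u)$.

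### 1.2 Prefix Discrepancy in the Worst Case

It is shown in [BJMSS22] that their bound cannot be improved unless Theorem 1.1 can. Our main work is therefore in the worst case.

**Theorem 1.3** (Worst-case bound). *For all $v_1,\dots,v_T\in\mathbb B_2^d$,*
$$\mathsf{PrefixDisc}(v_1,\dots,v_T)=O\Big(\sqrt{\log d}\,\log^5\Big(2+\frac{\log T}{\log d}\Big)\Big).$$

For example, every sequence of length $\exp((\log d)^{O(1)})$ has prefix discrepancy $O(\sqrt{\log d}\,(\log\log d)^5)$. At the parameters of Kintali's example, the upper and lower bounds are both powers of $\log\log T$. We do not remove the factor $\sqrt{\log d}$, so for $T=\mathrm{poly}(d)$ we only match Theorem 1.1. The proof does not give an efficient algorithm.

### 1.3 Technical Overview

**Levels.** We organize the sequence into a tree of depth at most $g\approx\log T/\log d$. A prefix sum is then a sum of one vector from each level along a path. Steps at lower levels are used to cancel the contributions of higher levels, so that the covariances along any path add up to at most $I$. The choice of prefix can still align the $g$ vectors, which costs the factor $\sqrt g$ in Theorem 1.1.

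**Freezing.** Only a few coordinates can be aligned at once. While descending the tree, we occasionally *freeze* the largest coordinate and cancel almost all later contributions to it.

**Tiers.** This cancellation is impossible at some levels. A log-determinant argument shows that each frozen coordinate spoils only $O(\log^2g)$ of them. We freeze so rarely that at most half of the levels are spoiled. These levels pass to a second *tier*, which has its own frozen coordinates, and so on for $O(\log g)$ tiers.

**From partial to full colorings.** The construction leaves out some steps, and which ones depends on the frozen coordinates. We therefore treat signing as a game whose strategies can be averaged. At each node of the tree we apply the minimax theorem afresh, after the frozen coordinates are known. This loses only $O(1/g)$ per level.

**Earlier ideas.** Lemma 2.1 is the splitting argument of [KL26], stated as a game. The first half of Lemma 2.2 is the contracting filter behind the self-balancing walk [ALS21]. Controlling the corrections of such a filter by a Komlós bound comes from [OAI26], and minimax reductions to weights appear in [GFL26, OAI26]. Freezing large coordinates is standard in partial coloring [LM15]. The averaging in Section 4.2 is the cup-game argument of Dietz and Sleator [DS87]. Section 3 follows the block scheme of [BJMSS22].

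## 2 Preliminaries

**Notation.** Logarithms are natural, $a_+=\max(a,0)$, and matrix norms are operator norms. For a positive semidefinite (PSD) matrix $\Gamma$, put
$$|u|_\Gamma=\min\{\|x\|_2:u=\Gamma^{1/2}x\},$$
which is infinite off the range of $\Gamma$. Then $\Gamma'\preceq\Gamma$ if and only if $|\cdot|_{\Gamma'}\ge|\cdot|_\Gamma$. We also use the standard identity
$$|y|_{A+A'}^2=\min_{u+u'=y}\big(|u|_A^2+|u'|_{A'}^2\big),\tag{1}$$
whose minimizer is linear in $y$ on the range of $A+A'$.

**Interval strategies.** At step $t$, a *strategy* offers a closed interval, possibly a single point, that depends on $x_1,\dots,x_{t-1}$. An opponent then picks $x_t$ in this interval. The *offset* of an interval is its distance from $0$. An interval of length at least $2$ and offset at most $1$ contains $+1$ or $-1$.

Strategies can be averaged. We offer the Minkowski average of their intervals, and write the opponent's choice as the corresponding average of one point from each. Lengths average, while offsets and convex functions of the outcome are at most their averages.

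**Lemma 2.1** (Splitting). *Let $P$ be a probability measure on $\mathbb R^D$ with finite first moment, concentrated on a Borel set $\mathcal K$. Suppose $d_{\rm TV}(P,P+2u_t)\le\kappa$ for $t\le n$. There is a strategy whose intervals lie in $[-1,1]$, have length at least $1-\kappa$ and have offset at most $\kappa$, such that always*
$$\mathrm{mean}(P)+\sum_tx_tu_t\in\mathrm{conv}\,\mathcal K.$$

*Proof.* We induct on $n$, for all $D$ at once. The case $n=0$ is standard. Let $P^\pm=P\pm u_n$, and define a probability measure on $\mathbb R^{D+1}$ by
$$Q=\tfrac12(P^+\vee P^-)\otimes\delta_0+\tfrac12(P^+\wedge P^-)\otimes\delta_1 .$$
Its mean is $(\mathrm{mean}(P),\beta)$ with $\beta\in[\frac{1-\kappa}2,\frac12]$. It is concentrated on the points $(y,0)$ for which at least one of $y\pm u_n$ is in $\mathcal K$, and the points $(y,1)$ for which both are.

The map $P\mapsto Q$ is monotone, preserves mass and commutes with translations. Applying it to $P\wedge(P+2u_t)$ gives $d_{\rm TV}(Q,Q+2(u_t,0))\le\kappa$. So we can play the first $n-1$ steps by induction.

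The outcome is a convex combination of points of the two kinds, with total weight $\beta$ on the second kind. Moving the points of the first kind into $\mathcal K$ shifts the combination by $su_n$, where $|s|\le1-\beta$. Points of the second kind can be moved either way. We may therefore offer $[s-\beta,s+\beta]$. ∎

We also use the following fact from [KL26]. For every $n$, there is a symmetric probability measure on $[-6,6]^n$ that is within total variation distance $\|u\|_2/\sqrt{12}$ of its translate by any $u$.

**Lemma 2.2** (Filter). *Let $z_1,\dots,z_n$ be vectors of norm at most $\delta\le1/2$ in a Euclidean space, and let $D_1,\dots,D_n$ be linear contractions. For $x\in\mathbb R^n$, put $S_0=0$ and $S_t(x)=D_tS_{t-1}(x)+x_tz_t$. Let $E\in\mathbb R^{d\times n}$ and $\nu>0$. There is a lower triangular matrix $M$ such that:*

1. *$\|S_t(M\eta)\|\le\|\eta\|_2$ for all $t$ and $\eta$;*
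2. *$\|EM\|\le\nu$;*
3. *$\|Me_t-e_t\|_2\le3\delta$ for all but at most $\delta^{-2}d\log(1+4\|E\|^2/\nu^2)$ indices $t$.*

*Proof.* Define $x=M_0\omega$ by $x_t=\omega_t-p_t$, where $p_t=\langle z_t,D_tS_{t-1}\rangle$. Then
$$\|S_t\|^2+p_t^2+(1-\delta^2)x_t^2\le\|S_{t-1}\|^2+\omega_t^2 .$$
Summing gives $\|S_t\|\le\|\omega\|_2$ and $\|M_0\|\le2$. For $\omega=e_t$ we have $x_t=1$ and $\|S_t\|\le\delta$, so summing over the later steps gives $\|M_0e_t-e_t\|_2\le\delta$.

Let $M_1$ be the lower triangular Cholesky factor in
$$M_1M_1^\top=\big(I+\nu^{-2}(EM_0)^\top EM_0\big)^{-1},$$
and set $M=M_0M_1$. Since $\|M_1\|\le1$, item 1 holds, and item 2 follows from the definition of $M_1$.

The diagonal entries of $M_1$ are at most $1$, and the product of their squares is at least $(1+4\|E\|^2/\nu^2)^{-d}$. Hence all but the stated number are at least $1-\delta^2/2$. For these indices $\|M_1e_t-e_t\|_2\le\delta$, which gives item 3. ∎

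## 3 Smoothed Analysis of Prefix Discrepancy

We deduce Theorem 1.2 from Theorem 1.3, using the rounding lemma of [LSV86] (see also [BJMSS22]). It says that if every subsequence has prefix discrepancy at most $\Delta/2$, then any fractional signing in $[-1,1]^n$ can be rounded to a signing while changing each prefix sum by at most $\Delta$ in $\ell_\infty$.

*Proof of Theorem 1.2.* Put
$$n_1=\lceil32\epsilon^{-2}\log(dT^{c+1})\rceil,\qquad n_2=8d^2n_1,\qquad n=n_1n_2 .$$
Cut the sequence into blocks of length $n$, and cut each block into $n_2$ pieces of length $n_1$. We have $\mathbb E\,v_tv_t^\top\succeq\epsilon^2I$ and $\|v_t\|_2\le2$. By the matrix Chernoff bound [Tro12], a given piece fails to satisfy $\sum v_tv_t^\top\succeq I$ with probability at most $de^{-n_1\epsilon^2/32}\le T^{-c-1}$. Assume that no piece of a complete block fails.

Let $\Delta\ge1$ be twice the largest possible prefix discrepancy of at most $n$ vectors of norm at most $2$. By [BG81], $\Delta\le8d$. We maintain the invariant that the sum $w$ at the start of each block has $\|w\|_\infty\le\Delta$.

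In each piece of the block, take the solution of $\sum x_tv_t=-w/n_2$ with least Euclidean norm. It satisfies $\|x\|_1\le\sqrt{n_1d}\,\Delta/n_2\le1$. The running fractional sum therefore stays within distance $2$ of the segment from $w$ to $0$, and ends at $0$. Rounding restores the invariant and keeps all prefix sums at most $2\Delta+2$.

A final incomplete block is signed directly. Since $\log n=O(\log d+\log(1/\epsilon)+\log\log T)$, Theorem 1.3 bounds $\Delta$ as required. ∎

## 4 Prefix Discrepancy in the Worst Case

We now prove Theorem 1.3. Set
$$g=\Big\lceil\frac{\log T}{\log d}\Big\rceil+4,\qquad h=\lceil\log_2g\rceil+2,\qquad K=2h^2,\qquad W=3\cdot2^{28},$$
$$L=d^{C_0h},\qquad b=\log L,\qquad\tau=C_1\sqrt h,\qquad R=40\,\tau h^3\sqrt{Kb}.$$
The absolute constant $C_1$ is fixed in Section 4.3, and the integer $C_0$ is then chosen large. Since $L\ge(dg)^{C_0/2}$, each of the fixed polynomials in $d$ and $g$ that occur below is at most $\sqrt L$. Note that $R=O(h^5\sqrt{\log d})$.

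For a PSD matrix $\Gamma$ and a set $B\subseteq[d]$, define the PSD matrix $\Gamma[B]$ and the number $\psi(\Gamma,B)$ by
$$|u|^2_{\Gamma[B]}=|u|_\Gamma^2+g\sum_{a\in B}u_a^2,\qquad\psi(\Gamma,B)=\log\det(I+g\,\Gamma_{BB}).$$
Here $\Gamma_{BB}$ is the principal submatrix indexed by $B$. The matrix $\Gamma[B]$ increases with $\Gamma$ and decreases with $B$, and $\Gamma[B]_{aa}\le1/g$ for $a\in B$.

### 4.1 Histories and the Main Lemmas

A *history* of length $j\le g$ records one path down the tree. It consists of PSD matrices $I=\Gamma^0\succeq\dots\succeq\Gamma^j$ and vectors $Y_i^l\in\mathbb R^d$, for *levels* $l\in[j]$ and *tiers* $i\in[h]$. Its *sum* is $Z=\sum_{i,l}Y_i^l$. It determines *frozen sets* $B_i^l$, initially empty, by the following rules.

- The *rank* of level $l$ is the least $i$ such that
$$\psi(\Gamma^{l-1},B_i^{l-1})-\psi(\Gamma^l,B_i^{l-1})\le1/h.\tag{2}$$
Tier $h$ never freezes a coordinate, so the rank exists.
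- Tier $i$ is *active* at level $l$ if $i$ is at most the rank. Otherwise we require $Y_i^l=0$.
- The active levels of each tier are grouped into consecutive *rounds* of $K$ levels. At the end of each round, a tier $i<h$ freezes the unfrozen coordinate, if there is one, at which its running sum $\sum_lY_i^l$ is largest in absolute value. Ties are broken by index.

The variance allowed to tier $i$ at level $l$ is
$$\Sigma_i^l=\Gamma^{l-1}[B_i^{l-1}]-\Gamma^l[B_i^{l-1}].$$

We next define potentials. Fix a tier $i$, an integer $n\le g$ and a power of two $J\le n$. A *list* is a sequence $f_1,f_2,\dots$ of $\min(2J-1,n)$ signed coordinate vectors with distinct coordinates. Write $\theta_p=(f_1+\dots+f_p)/p$ and $\lambda=J\sqrt{Kb}/(\tau h)$, and put
$$\Phi_{i,n,J}=\sum_{\text{lists}}\ \prod_{\substack{J\le p<2J\\p\le n}}\ \prod_{l\text{ in round }n+1-p}\exp\Big(\lambda\langle\theta_p,Y_i^l\rangle-\frac{\lambda^2\tau^2}2\theta_p^\top\Sigma_i^l\theta_p\Big).$$
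The product includes only levels that have already occurred. A history is *valid* if every level satisfies two invariants.

> **Invariant 1:** $|Y_i^l(a)|\le8\tau\sqrt{b\,\Sigma_i^l(a,a)}$ for all $i$ and $a$.
>
> **Invariant 2:** The level multiplies each $\Phi_{i,n,J}$ by at most $L^{28}$.

**Lemma 4.1** (Valid histories are bounded). *The sum of a valid history satisfies $\|Z\|_\infty\le R$.*

The next lemma produces one level. A *window* is a sequence of $L^{26}$ *cells*, each carrying a PSD matrix $\Gamma_c$, together with at most $2L^4$ *steps* $v_t$, at most one in each cell.

**Lemma 4.2** (One window). *Fix $\Gamma\preceq I$ and sets $B_1,\dots,B_h$ with $B_h=\emptyset$. Consider a window with $\Gamma_c\preceq\Gamma$ and $|v_t|^2_\Gamma\le2$. One can designate at most $L$ steps as dropped, and at most $L^{19}$ cells as irregular, including all cells that contain steps, so that the following holds.*

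*For every valid history of length less than $g$ that ends with $\Gamma,B_1,\dots,B_h$, there is a strategy for the steps, together with vectors $\Delta_c$ and $Y_{c,i}$ determined by the play before cell $c$, such that:*

1. *Every interval lies in $[-5W,5W]$ and has offset at most $1/2$. Its length is at least $W$ unless the step is dropped.*
2. *For every cell $c$, appending $\Gamma_c$ and $(Y_{c,i})_i$ gives a valid history, and*
$$\sum_{t\text{ before }c}x_tv_t+\sum_{c'\le c}\Delta_{c'}=\sum_iY_{c,i}.$$
3. *$|\Delta_c|_{\Gamma_c}\le L^{9/2}$ for all cells, and $|\Delta_c|_{\Gamma_c}\le L^{-5/2}$ for regular cells.*
4. *$\|\sum_tx_tv_t+\sum_c\Delta_c\|_2\le L^{-2g}$. If there are no steps, then all $\Delta_c=0$.*

A *node* of depth $j\le g$ consists of a sequence $(v_t)_{t\in F}$, a PSD matrix $\Gamma\preceq I$, and sets $B_1,\dots,B_h$, such that
$$B_h=\emptyset,\qquad|F|\le L^{g-j},\qquad|v_t|_\Gamma^2\le1+j/g .$$
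Write $S_s$ for the sum of the first $s$ terms $x_tv_t$, where $0\le s\le|F|$.

A *profile* $(\ell_t,\beta_t,\rho_s)$ is *achievable* at the node if, for every valid history of length $j$ ending with $\Gamma,B_1,\dots,B_h$, some strategy has interval lengths at least $\ell_t$, has offsets at most $\beta_t$, and guarantees
$$\|Z+S_s\|_\infty\le\rho_s\ \text{ for all }s,\qquad\|S_{|F|}\|_2\le|F|L^{-2g}.$$
Since strategies can be averaged, the achievable profiles form a convex set. Put $\varepsilon_j=(g-j)/(4g)$, and define the *deficiency* of step $t$ by
$$\mathrm{def}_j(t)=(3-\varepsilon_j-\ell_t)_++(\beta_t-\tfrac12-\varepsilon_j)_+ .$$

**Lemma 4.3** (Recursion). *Every node of depth $j$ has an achievable profile with $\sum_t\mathrm{def}_j(t)\le6L^3$ and $\rho_s\le R+\varepsilon_j$ for all $s$.*

Before proving the lemmas, we derive the theorem.

*Proof of Theorem 1.3.* Concatenate $L^4$ copies of the input. With $\Gamma=I$ and empty frozen sets, this is a node of depth $0$. Apply Lemma 4.3 with the empty history.

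Some copy has total deficiency at most $6/L\le1/4$. Every interval offered on that copy has length at least $2$ and offset at most $1$, so we can pick a sign from it. On the other copies we pick arbitrary points. Each prefix sum of the chosen copy is a difference of two vectors of $\ell_\infty$-norm at most $R+1$. ∎

### 4.2 Proof of Lemma 4.1

**The tiers shrink.** Let $g_i$ be the number of active levels of tier $i$. The quantity $\psi(\Gamma^l,B_i^l)$ starts at $0$ and is nonnegative. Decreasing $\Gamma$ cannot increase it. By Fischer's inequality, freezing one coordinate increases it by at most $\log(1+g)\le h$.

Tier $i$ freezes at most $g_i/K$ coordinates, so the left sides of (2) add up to at most $hg_i/K$. Tier $i+1$ is active only where (2) fails for tier $i$. Hence $g_{i+1}\le h^2g_i/K=g_i/2$, and tier $h$ is never active.

Now fix a tier $i<h$ and omit its index. Since frozen sets only grow, telescoping gives
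$$\sum_{l>l_0}\Sigma^l\preceq\Gamma^{l_0}[B^{l_0}]\preceq I.\tag{3}$$

**Unfrozen coordinates.** Suppose the latest active level belongs to round $n$. Let $Z_r$ be the tier's sum at the end of round $r<n$, with $Z_0=0$, and let $Z_n$ be its current sum.

Let $f_1=\pm e_a$, where $a$ was unfrozen when round $n$ began. For $2\le p\le n$, let $f_p$ be the coordinate vector frozen at the end of round $n+1-p$, signed according to its value at that time. The greedy rule gives $\langle\theta_p,Z_{n-p}\rangle\le\langle\theta_{p+1},Z_{n-p}\rangle$ for $p<n$. Therefore
$$\langle f_1,Z_n\rangle\le\sum_{p=1}^n\langle\theta_p,Z_{n+1-p}-Z_{n-p}\rangle.\tag{4}$$

Consider the terms with $J\le p<2J$. They involve at most $JK$ levels, so Invariant 2 gives
$$\Phi_{i,n,J}\le(2d)^{2J}L^{28JK}\le L^{30JK}.$$
Each $p\theta_p$ is a sum of dyadic blocks of the list, at most one of each of at most $h$ sizes. The blocks of any one size have total squared norm at most $2J$. By Cauchy–Schwarz and (3), the sum of $\theta_p^\top\Sigma^l\theta_p$ over these levels is at most $2h^2/J$. These terms of (4) therefore contribute at most
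$$\frac{\lambda\tau^2h^2}J+\frac{30JKb}\lambda=31\,\tau h\sqrt{Kb}.$$
There are at most $h$ values of $J$, so $|Z_n(a)|\le31\,\tau h^2\sqrt{Kb}$.

**Frozen coordinates.** The same bound holds for a coordinate $a$ at the level $l_0$ where it is frozen. By (3), $\sum_{l>l_0}\Sigma^l(a,a)\le1/g$. Invariant 1 and Cauchy–Schwarz then bound its later movement by $8\tau\sqrt b$. Summing over the tiers proves the lemma. ∎

### 4.3 Proof of Lemma 4.2

For a cell $c$, let $i(c)$ be the least $i$ with $\psi(\Gamma,B_i)-\psi(\Gamma_c,B_i)\le1/h$. Put $\Sigma_{c,i}=\Gamma[B_i]-\Gamma_c[B_i]$. These are the rank and the variances of the level obtained by appending $\Gamma_c$.

**Two linear maps.** By (1), there is a linear *damping* map $D_{c,i}$ on the range of $\Gamma$ such that
$$|D_{c,i}y|^2_{\Sigma_{c,i}}+|y-D_{c,i}y|^2_{\Gamma_c[B_i]}=|y|^2_{\Gamma[B_i]}.\tag{5}$$
In particular, $D_{c,i}$ is a contraction for $|\cdot|_{\Gamma[B_i]}$.

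There is also a linear *transfer* map $H_c$ such that, with $B=B_{i(c)}$,
$$|H_cy|^2_{\Gamma[B]}\le e^{1/h}|y|_\Gamma^2,\qquad|H_cy-y|_{\Gamma_c}\le2|y|_\Gamma.\tag{6}$$
To construct it, use (1) to write $y=y'+y''$ with $|y'|^2_{\Gamma_c}+|y''|^2_{\Gamma-\Gamma_c}=|y|_\Gamma^2$. Let $N=g^{-1}I+(\Gamma_c)_{BB}$. The matrix $N^{-1/2}(\Gamma-\Gamma_c)_{BB}N^{-1/2}$ is PSD, and by the definition of $i(c)$ its eigenvalues $\mu_k$ satisfy $\prod_k(1+\mu_k)\le e^{1/h}$. Hence
$$\min_z\Big(|z|^2_{\Gamma_c}+g\|(y''+z)_B\|_2^2\Big)=|y''_B|_N^2\le(e^{1/h}-1)\,|y''|^2_{\Gamma-\Gamma_c}.$$
Set $H_cy=y''+z$ for the minimizer $z$, which is linear in $y$. By (1), $|y''+z|_\Gamma^2\le|y''|^2_{\Gamma-\Gamma_c}+|z|^2_{\Gamma_c}$. Both parts of (6) follow.

**The trajectory of a step.** Step $t$ starts with vector $v_t$ and tier $\infty$. At each later cell $c$, we update it as follows.

- If its tier exceeds $i(c)$, apply $H_c$ and lower its tier to $i(c)$.
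- Then apply $D_{c,i}$, where $i$ is its current tier.

Call the result $u_t(c)$. There are at most $h$ transfers, and $|\cdot|_\Gamma\le|\cdot|_{\Gamma[B_i]}$. So the vector always has norm at most $\sqrt{2e}<3$ in the norm $|\cdot|_{\Gamma[B_i]}$ of its tier.

By (5) and (6), its change at cell $c$ has $|\cdot|_{\Gamma_c}$-norm at most $9$. Moreover, the squared norms of the changes caused by damping add up to at most $9h$.

Call a cell irregular if it contains a step, or if some trajectory changes there by more than $L^{-7}$ in this norm. The number of irregular cells is at most $2L^4(1+h+9hL^{14})\le L^{19}$.

Given coefficients $x_t$, define

- $\Delta_c$ as the sum over steps before $c$ of $x_t$ times the change of trajectory $t$ at $c$;
- $Y_{c,i}$ as the sum of $x_tu_t(c)$ over the steps that are in tier $i$ at $c$.

The identity in item 2 holds, and $Y_{c,i}=0$ for $i>i(c)$. Item 3 holds whenever all $|x_t|\le5W$.

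**Bounding the variances.** Write $Y_{c,i}=D_{c,i}y_{c,i}$, where $y_{c,i}$ is the corresponding sum just before damping. Let $c_i(t)$ be the first cell after step $t$ with $i(c)\le i$. Let $S_t^i$ be the contribution of the steps up to $t$ to $y_{c_i(t),i}$, or zero if $c_i(t)$ does not exist.

At cell $c_i(t)$, every step up to $t$ has tier at most $i$. At each later cell, the vectors in tier $i$ are either all damped or all moved to a lower tier. Consequently
$$S_t^i=D_t^iS_{t-1}^i+x_t\hat u_t^i,$$
where $D^i_t$ is a contraction for $|\cdot|_{\Gamma[B_i]}$ and $|\hat u_t^i|_{\Gamma[B_i]}\le3$. For the same reason, $y_{c,i}$ is a contraction of $S_t^i$ for the last $t$ with $c_i(t)\le c$, or is zero if there is no such $t$.

Put $U=4W$, $\sigma=12U^2$, $\delta=10^{-3}U^{-2}$ and $C_1=3\sigma/\delta$. Apply Lemma 2.2 in the direct sum of these $h$ Euclidean spaces, with
$$z_t=\frac\delta{3\sqrt h}(\hat u_t^1,\dots,\hat u_t^h),\qquad\nu=L^{-3g}.$$
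For $E$, take the matrix whose columns are the final vectors of the trajectories. Then $\|E\|\le L^3$, so at most $L$ steps violate item 3 of Lemma 2.2. These are the dropped steps. Nothing so far depends on the history beyond $\Gamma$ and the sets $B_i$.

Let $x=M\eta$, where $\eta$ vanishes on the dropped steps. Suppose its other entries are independent $N(0,\sigma^2)$. By Lemma 2.2 and (5), each $Y_{c,i}$ is then a centered Gaussian vector with covariance at most $\tau^2\Sigma_{c,i}$.

**Choosing the coefficients.** Fix the history. Let $\mathcal K$ be the set of $\eta$ for which both $\eta$ and $-\eta$ give a valid extension at every cell. This set is closed, convex and symmetric.

Each inequality in Invariant 1 fails with probability at most $2L^{-32}$. No potential increases in expectation, so by Markov's inequality each inequality in Invariant 2 fails with probability at most $L^{-28}$. A union bound over the $L^{26}$ cells shows that $\mathcal K$ has probability at least $1-1/L$.

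Let $P$ be the product of two measures: the Gaussian conditioned on $\mathcal K$, and the measure of [KL26] rescaled to the cube $[-\frac14,\frac14]^n$, where $n$ is the number of steps. Then $P$ has mean zero. For each step that is not dropped, put $w_t=U(e_t,Me_t-e_t)$. We have
$$d_{\rm TV}(P,P+2w_t)\le\frac U\sigma+\frac2L+42U\delta\le\frac1{4U}.$$
Lemma 2.1 gives a strategy for the entries of $\eta$ that guarantees
$$\eta\in\mathcal K,\qquad\|x-\eta\|_\infty\le1/4 .$$
Its intervals lie in $[-U,U]$, have length at least $U/2$ and have offset at most $1/4$.

The matrix $M$ is lower triangular, and $M_{tt}\ge1/2$ on steps that are not dropped. So this is also a strategy for $x$, and it satisfies item 1. Item 2 holds because $\eta\in\mathcal K$. The sum in item 4 equals $EM\eta$, whose norm is at most $L^{-3g}\cdot L^3\le L^{-2g}$. ∎

### 4.4 Proof of Lemma 4.3 via Minimax

We use downward induction on $j$. If $|F|\le2L^3$, the zero strategy works by Lemma 4.1. Assume $|F|>2L^3$, which forces $j<g-3$.

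**Reduction to weights.** Consider nonnegative weights with
$$\alpha_t\le\frac1{2L^3},\qquad\sum_t\alpha_t\le1,\qquad\sum_s\gamma_s\le1 .$$
We will show that for any such weights, some achievable profile satisfies
$$\sum_t\alpha_t\,\mathrm{def}_{j+1}(t)+\sum_s\gamma_s(\rho_s-R-\varepsilon_{j+1})_+\le20/L.\tag{7}$$

The left side is convex in the profile and linear in the weights, and the weights form a compact convex set. By the minimax theorem, one achievable profile makes it at most $1/(4g)=\varepsilon_j-\varepsilon_{j+1}$ for all weights simultaneously.

For this profile, $\rho_s\le R+\varepsilon_j$. The $2L^3$ largest values of $\mathrm{def}_{j+1}$ have average at most $1/(4g)$, so all other steps have $\mathrm{def}_j=0$. This proves the lemma, given (7).

**Laying out the steps.** Put $q_t=\alpha_t+1/|F|\le L^{-3}$. Inside $[0,3]$, lay out consecutive segments of lengths $\gamma_0,q_1,\gamma_1,q_2,\dots$, and place each step at the left end of its segment. Step $t$ has *class* $r\ge0$ if $L^{-r-4}<q_t\le L^{-r-3}$.

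For each $r\ge0$ we build a strategy, called *option $r$*. Cut $[0,3)$ into windows of length $L^{-r}$, and cut each window into cells of length $L^{-r-26}$. A window contains at most $2L^4$ steps of class $r$, at most one per cell.

Call a step *light* if its class is at least $r+28$, so that $q_t\le L^{-r-31}$. Let $F_c$ be the set of light steps in cell $c$. Their total weight is at most twice the length of the cell. Since every $q_t\ge1/|F|$, we have $|F_c|\le|F|/L$.

Choose a maximum-volume basis $P_c\subseteq F_c$ for the span of these light vectors. By Cramer's rule, each of them is a combination of the basis with coefficients in $[-1,1]$. Define $\Gamma_c\preceq\Gamma$ by
$$|u|^2_{\Gamma_c}=|u|_\Gamma^2+|u|_{A_c}^2,\qquad A_c=dg\sum_{t\in P_c}v_tv_t^\top .$$
Then $|v_t|^2_{\Gamma_c}\le1+(j+1)/g$ for $t\in F_c$. Also, any vector $\Delta$ in the range of $\Gamma_c$ is a combination of the basis whose coefficients have $\ell_1$-norm at most $d\sqrt g\,|\Delta|_{\Gamma_c}$.

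**Playing option $r$.** Given the history, proceed as follows.

1. In each window, play the steps of class $r$ by Lemma 4.2.
2. In each cell, realize $\Delta_c$ by coefficients on $P_c$. These are known when the cell begins. Their $\ell_1$-norm is at most $L^{-2}$ in a regular cell, and at most $L^5/2$ in any cell.
3. In each regular cell, add the inductive strategy for the node $(F_c,\Gamma_c,B_1',\dots,B_h')$ and the extended history. Here the $B_i'$ are the frozen sets of that history.

All other coefficients are zero. Each $B_i'$ is $B_i$ with at most one coordinate added. So a cell has at most $(d+1)^h\le L$ possible nodes, and we use the worst of their profiles at each step. The resulting profile does not depend on the history.

Completed windows and cells leave a total remainder of norm at most $|F|L^{-2g}\le L^{-g}$. In particular, the condition on the final sum holds.

**The cost of option $r$.** Assign each step a *nominal length*: $W$ for class $r$, $3-\varepsilon_{j+1}$ for light steps, and $0$ otherwise. Evaluate the left side of (7) with the nominal lengths as the targets. There are three contributions.

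- *Dropped steps* contribute at most $3L^r\cdot L\cdot L^{-r-3}\cdot W=O(L^{-2})$. The other steps of class $r$ contribute nothing.

- *Irregular cells* have total length at most $3L^{-7}$, and their light steps have total weight at most $6L^{-7}$. In such a cell, offsets are at most $L^5$. By Lemmas 4.1 and 4.2, also $\|Z+S_s\|_\infty\le R+L^5$. These cells contribute $O(L^{-2})$.

- In a *regular cell*, the coefficients realizing $\Delta_c$ add at most $L^{-2}$ to each offset. By item 2 of Lemma 4.2 and induction,
$$\|Z+S_s\|_\infty\le R+\varepsilon_{j+1}+L^{-2}+L^{-g}.$$
These errors contribute $O(L^{-2})$. The inductive deficiencies, summed over all cells and their possible nodes, contribute at most
$$3L^{r+26}\cdot L\cdot6L^3\cdot L^{-r-31}=18/L .$$

For the prefix sums, we bounded the term of each $s$ by integrating over its segment of length $\gamma_s$. The total is at most $20/L$.

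**Averaging the options.** Give option $r$ weight $2^{-r-1}$. For all sufficiently large $r$ it is the zero strategy, so this is a finite average. A step of class $r'$ is light in every option $r\le r'-28$. Its average nominal length is therefore
$$2^{-r'-1}W+(3-\varepsilon_{j+1})\big(1-2^{27-r'}\big)_+\ \ge\ 3-\varepsilon_{j+1},$$
because $W=3\cdot2^{28}$. By convexity, the averaged strategy satisfies (7). ∎

## 5 Open Problems and Future Directions

**Removing the dimension.** The statement one would most like to have is the following, which we have not proved.

**Open Problem 5.1.** *Is $\mathsf{PrefixDisc}(v_1,\dots,v_T)\le(\log\log T)^{O(1)}$, uniformly in $d$?*

Kintali's example shows that this would be optimal up to the exponent. The remaining factor $\sqrt{\log d}$ in our bound comes from a single window. A window must contain more than $d$ steps so that its sum can be returned to zero, and within it we use only a union bound. Even an $o(\sqrt{\log T})$ bound for $T=d$ is open.

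**The exponent and algorithms.** We have not optimized the exponent $5$. It would also be interesting to attain Theorem 1.3 in polynomial time, as is possible for Theorem 1.1 [AA26].
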